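\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}\newcommand{\TT}{\mathbb T}
\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}\newcommand{\cA}{\mathcal A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Short cycles and local limits of random simple triangulations in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study uniformly random loopless triangulations and simple triangulations whose genus is proportional to their size. We prove that they converge locally to Curien's planar stochastic hyperbolic triangulation and to its simple core, respectively. This establishes the Benjamini--Curien conjecture in its original loopless form and answers a question of Budzinski and Louf. We also count both families up to a factor $1+o(1)$. The main step is a Poisson law for non-contractible loops and double edges, whose proof adapts the factorial moment argument of Gatignol and Thomas for hyperbolic surfaces with many cusps.
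\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns random triangulations of large genus in which loops, or both loops and multiple edges, are forbidden. Our approach comes from the work of Gatignol and Thomas \cite{GT} on short geodesics of random hyperbolic surfaces. Section \ref{sec:lit} reviews the related literature.

A \emph{triangulation} $T$ of size $|T|=n$ is a closed connected oriented surface glued from $2n$ triangles. It is \emph{rooted} if an oriented edge is distinguished. Every triangulation is of \emph{type 1}. It is of \emph{type 2} if it has no loops, and of \emph{type 3} if it also has no multiple edges. In positive genus, type 3 triangulations are exactly the simplicial ones. Let $\tau_\ell(n,g)$ be the number of rooted type $\ell$ triangulations of size $n$ and genus $g$, and let $T^\ell_{n,g}$ be a uniformly random one. We work in the regime $g/n\to\theta\in(0,\frac12)$, where the average degree tends to $6/(1-2\theta)$.

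Benjamini and Curien conjectured that $T^2_{n,g}$ converges locally to a planar stochastic hyperbolic triangulation, or PSHT \cite{Cu}. Budzinski and Louf \cite{BL} proved the analogue for type 1 and asked whether it extends to types 2 and 3. Their proof relies on the Goulden--Jackson recurrence, which is not available for these types. For type 3 the spatial Markov property is also partly lost. We answer the question for both types and every $\theta\in(0,\frac12)$.

\subsection{Main results}

All our formulas use one parameter $h\in(0,\frac14)$. Put $(c_1,c_2,c_3)=(8,2,-1)$ and
\begin{gather*}
z=\sqrt{1-4h},\qquad A=\frac{z(1+8h)}{6h}-\log\frac{1+z}{1-z},\\
x_1=\frac{h}{(1+8h)^{3/2}},\qquad x_2=\frac{h}{(1+2h)^3},\qquad x_3=h(1-h)^3,\\
\eta_\ell=\frac{z(1+c_\ell h)}{6h},\qquad \xi_\ell=\frac1{z^2}+\frac{2h(1+c_\ell h)}{z^4},\qquad \Theta_\ell=\frac{A}{2\eta_\ell}.
\end{gather*}
Each $\Theta_\ell$ is a decreasing bijection from $(0,\frac14)$ to $(0,\frac12)$, by Lemma \ref{lem:param}.

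We begin with the local limits. Let $\TT^2_h$ be Curien's loopless PSHT with parameter $\kappa=x_2(h)$. To define $\TT^3_h$, condition the root edge of $\TT^2_h$ to lie neither on nor inside a cycle of length two. Then collapse each maximal such cycle, with its interior, to a single edge.

\begin{theorem}\label{thm:local}
Let $\ell\in\{2,3\}$. Assume that $n\to\infty$ and $g/n\to\theta\in(0,\frac12)$, and let $\Theta_\ell(h)=\theta$. Then
\[T^\ell_{n,g}\xrightarrow{(d)}\TT^\ell_h\]
for the local topology.
\end{theorem}

We next turn to enumeration. Define
\[
\mu_1=\frac{1-4h}{2h},\qquad \mu_2=\frac{1-4h}{4h^2},\qquad \Lambda_1=0,\quad\Lambda_2=\mu_1,\quad\Lambda_3=\mu_1+\mu_2 .
\]

\begin{theorem}\label{thm:count}
Let $\ell\in\{2,3\}$. Assume that $n\to\infty$ and $g/n\to\theta\in(0,\frac12)$. Put $s=2g-\frac52$ and let $h=h(n,g)$ solve $\Theta_\ell(h)=s/(2n)$. Then
\[
\tau_\ell(n,g)\sim\frac{3h\,e^{-\Lambda_\ell}}{\pi^2(1-4h)^{5/4}}\,\sqrt{\frac{n}{n/s-\xi_\ell}}\;\frac{\Gamma(s)}{A^{s}\,x_\ell^{\,n}} .
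\]
\end{theorem}

The proof passes through the same formula for $\ell=1$. The factor $e^{-\Lambda_\ell}$ is the cost of excluding short non-contractible cycles. Call a cycle of length $\ell$ an \emph{$\ell$-cycle}. Let $N_\ell(T)$ be the number of unoriented free homotopy classes of non-contractible $\ell$-cycles in $T$.

\begin{theorem}\label{thm:poisson}
Let $\ell\in\{1,2\}$. Assume that $n\to\infty$ and $g/n\to\Theta_\ell(h)$. Then $N_\ell(T^\ell_{n,g})$ converges in distribution to a Poisson variable with mean $\mu_\ell(h)$.
\end{theorem}

\begin{remark}
If $\tanh(t/2)=z$, then $\mu_\ell=2\sinh^2(\ell t/2)/\ell$ for $\ell=1,2$. This is the Mirzakhani--Petri intensity $2\sinh^2(L/2)\,\mathrm dL/L$ of \cite{MP}, sampled on a lattice of mesh $t$. We do not treat longer cycles here.
\end{remark}

\subsection{Proof ideas and further discussion}

Gatignol and Thomas compute factorial moments of geodesic counts by cutting the surface. A bound on sums of products of volumes then decides which topological types of cut contribute. With many cusps, only two kinds survive: non-separating curves, and curves that cut off a minimal planar piece.

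The same dichotomy governs triangulations. Short cycles that cut off a planar piece are linear in number, and we remove them exactly by a substitution of generating functions. The remaining short cycles are non-separating and few, and factorial moments show that their homotopy classes are asymptotically Poisson. Lemma \ref{lem:product}, our counterpart of the product bound in \cite{GT}, disposes of all other cuts. Thus, after the substitution, a type $\ell$ triangulation is of type $\ell+1$ with probability bounded away from zero. Starting from type 1, we apply this twice.

The substitution changes the size by a random amount. We therefore fix the genus and give a triangulation of size $n$ the weight $x_\ell^n$. Returning to a fixed size requires a local limit theorem. For this we combine the independence of the planar pieces with asymptotics for the type 1 generating function, proved in Appendix \ref{app}. This last step does not cover the endpoints $\theta=0$ and $\theta=\frac12$.

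\subsection{Corollaries on systoles and ratios}

Let $\mathrm{sys}(T)$ be the length of a shortest non-contractible cycle of $T$.

\begin{corollary}\label{cor:sys}
If $g/n\to\Theta_1(h)$, then $\PP(\mathrm{sys}(T^1_{n,g})\ge\ell)\to e^{-\Lambda_\ell(h)}$ for $\ell=2,3$.
\end{corollary}

We also obtain the size and genus ratios, whose type 1 versions are due to \cite{BL} and \cite{Lo}.

\begin{corollary}\label{cor:ratio}
If $\ell\in\{2,3\}$ and $g/n\to\Theta_\ell(h)$, then
\[\frac{\tau_\ell(n-1,g)}{\tau_\ell(n,g)}\to x_\ell(h),\qquad \frac{n^2\tau_\ell(n,g-1)}{\tau_\ell(n,g)}\to\eta_\ell(h)^2.\]
\end{corollary}

\subsection{Comparison to related literature}\label{sec:lit}

The closest earlier work is \cite{BL}, which gives the local limit of $T^1_{n,g}$ and determines $\tau_1(n,g)$ up to a factor $e^{o(n)}$. Passing to a core, as we do, is suggested there as a possible strategy. Later work treats isoperimetry and distances \cite{BCL,Li2}, boundaries \cite{Li1} and the separating systole \cite{Lo}, always for type 1. We know of no earlier local limit or growth rate for types 2 and 3 when $g$ is proportional to $n$.

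Core decompositions are classical in the planar case \cite{Tu,Mu,AS} and in fixed genus \cite{Gao}. In those settings short non-contractible cycles are absent or negligible. Poisson laws for short curves in large genus originate with Mirzakhani and Petri \cite{MP}. Janson and Louf \cite{JL} proved one for maps with a single face, and sharp bivariate asymptotics for such maps are given in \cite{EFLW}.

The appendix uses the classical Liouville and Laplace transformations, with the constant taken from the Painlev\'e I equation \cite{Ka,GIKM}. Normalising a generating function by Painlev\'e I and then applying a local limit theorem is also the scheme used for Weil--Petersson volumes in \cite{Wa}.

\section{Definitions and background}

\subsection{Local convergence}

For an oriented edge $e$, the ball $B_R(T,e)$ consists of the faces incident to a vertex within distance $R-1$ of the origin of $e$. Local convergence means convergence in law of every ball around the root. For a fixed radius $R$ and a possible ball $b$, let $X_b(T)$ count the oriented edges $e$ with $B_R(T,e)=b$.

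Let $t$ be a rooted planar triangulation with $v$ vertices and one simple hole of perimeter $p$. We write $t\subset T$ if $T$ is obtained by filling the hole. Let $\TT^1_h$ be the type 1 PSHT with parameter $x_1(h)$, as in \cite{BL}.

\begin{theorem}[{\cite[Theorems 1 and 2, Section 1.3]{BL}, \cite[Theorem 1]{Cu}}]\label{thm:cited}\leavevmode
\begin{enumerate}[(i)]
\item If $g/n\to\Theta_1(h)$, then $T^1_{n,g}$ converges locally to $\TT^1_h$.
\item A random type 1 triangulation of the plane for which $\PP(t\subset T)$ depends only on $(p,v)$ is a mixture of the $\TT^1_h$, $0<h\le\frac14$. The parameter $h$ is almost surely a measurable function of $\TT^1_h$.
\item For $0<\kappa\le\frac2{27}$, there is exactly one law on type 2 triangulations of the plane with $\PP(t\subset T)=C_p\kappa^v$ for some constants $C_p$. It is the loopless PSHT with parameter $\kappa$.
\end{enumerate}
\end{theorem}

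\subsection{Cores}

In positive genus, a contractible $\ell$-cycle bounds exactly one disc, which we call an \emph{$\ell$-disc}. A type $\ell$ triangulation is \emph{reduced} if every $\ell$-disc is a face. For $\ell\le2$ this means that it has no $\ell$-disc. Its \emph{sites} are its edges if $\ell\le2$, and its faces if $\ell=3$. A \emph{decoration} of a site is the following planar piece.
\begin{itemize}
\item For $\ell=1$: a finite, possibly empty, sequence of parallel digons. Each consists of a triangle with a loop at one of the two ends, the loop being filled by a planar triangulation.
\item For $\ell=2$: a loopless triangulation of the digon, possibly a single edge.
\item For $\ell=3$: a simple triangulation of the triangle, possibly a single face.
\end{itemize}
The size of a decoration is its number of interior vertices. This is also the amount by which it increases $|T|$.

\begin{lemma}\label{lem:core}
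Every type $\ell$ triangulation of positive genus is obtained in a unique way from a reduced one, its \emph{core}, by decorating the sites.
\end{lemma}

\begin{proof}
If two $\ell$-discs overlap and are not nested, their boundaries cross at two distinct vertices. This is impossible for $\ell=1$, and for $\ell=3$ it would produce a double edge. For $\ell=2$, the boundary edges are then homotopic with fixed endpoints, and the outermost two bound a larger $2$-disc. The same holds for two $2$-discs lying on opposite sides of a common edge. So maximal $\ell$-discs have disjoint interiors, and for $\ell=2$ they share no edge. Collapsing them to edges ($\ell=2$) or emptying them ($\ell=3$) gives the core.

For $\ell=1$, consider the triangle just outside a maximal disc. Its other two sides are distinct and are not contractible loops, since otherwise the disc would not be maximal or the surface would be a sphere. Delete the disc and collapse this triangle to an edge. The triangles collapsed to a given edge form a sequence, which cannot close up in positive genus.

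Conversely, in a decorated reduced triangulation every $\ell$-disc lies in a decoration. Hence this procedure recovers the data.
\end{proof}

Planar triangulations of a loop have generating function $w=\frac12-\frac{1+2h}{2\sqrt{1+8h}}$ at $x_1(h)$, counted by interior vertices (see \cite{BL}). With the formulas of Mullin \cite{Mu} and Tutte \cite{Tu}, the generating functions of decorations at $x_\ell(h)$ are
\[
G_1=\frac1{1-2w}=\frac{\sqrt{1+8h}}{1+2h},\qquad G_2=(1-h)(1+2h),\qquad G_3=\frac{1-2h}{(1-h)^3}.
\]
These series converge for $h\le\frac14$, as do the generating functions of planar triangulations of each type. Note that
\begin{equation}\label{eq:sub}
x_{\ell+1}=x_\ell\,G_\ell^3\qquad(\ell=1,2).
\end{equation}

\subsection{Boltzmann triangulations}

For $g\ge1$ put
\[
F^\ell_g(h)=\sum_n\frac{\tau_\ell(n,g)}{6n}\,x_\ell(h)^n=\sum_T\frac{x_\ell(h)^{|T|}}{|\mathrm{Aut}\,T|},
\]
where $T$ runs over unrooted type $\ell$ triangulations of genus $g$. Let $\PP^\ell_{g,h}$ be the corresponding probability law. Conditioned on its size and rooted uniformly, $T$ is uniform.

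By Lemma \ref{lem:core}, the decorations are independent and identically distributed given the core. Their sizes have exponential tails and take both values $0$ and $1$. The core has size at least $2g-1$.

Let $\ell\le2$. A core of size $m$ has $3m$ sites, and $N_\ell(T)$ depends only on the core. The core is of type $\ell+1$ exactly when $N_\ell(T)=0$. So \eqref{eq:sub} gives
\begin{equation}\label{eq:step}
F^{\ell+1}_g(h)=F^\ell_g(h)\,\PP^\ell_{g,h}(N_\ell=0),
\end{equation}
and given $N_\ell=0$ the core has law $\PP^{\ell+1}_{g,h}$. All these series are finite, because the type 1 series is (Appendix \ref{app}).

From now on $g\to\infty$ and $s=2g-\frac52$. We let $h$ depend on $g$ and converge to a point of $(0,\frac14)$, which we also denote by $h$ in limits. Equivalently, all estimates are locally uniform in $h$.

\subsection{Factorial moments}

Write $(N)_k=N(N-1)\cdots(N-k+1)$. If non-negative integer random variables satisfy $\EE(N)_k\to\mu^k$ for every $k$, then they converge in distribution to a Poisson variable with mean $\mu$ \cite[Chapter 1]{Bo}.

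\section{Bounds and expansions for generating functions}

We will establish the following two statements, successively for $\ell=1,2,3$:
\begin{align}
&F^\ell_g(h)\sim\frac{h\,e^{-\Lambda_\ell}}{\sqrt{2\pi^3}\,z^{5/2}}\;\Gamma(s)A^{-s},\tag{F$_\ell$}\\
&\frac{X_b(T)}{6|T|}\to\PP\big(B_R(\TT^\ell_h)=b\big)\quad\text{in $\PP^\ell_{g,h}$-probability, for all $R$ and $b$.}\tag{L$_\ell$}
\end{align}

\subsection{Size and products}

Let $D_\ell=x_\ell\,\mathrm d/\mathrm dx_\ell=z^{-2}h(1+c_\ell h)\,\mathrm d/\mathrm dh$.

\begin{lemma}\label{lem:param}
We have $D_\ell A=-\eta_\ell$ and $D_\ell(\eta_\ell/A)=(\eta_\ell/A)(\eta_\ell/A-\xi_\ell)>0$. The function $\Theta_\ell$ decreases from $\frac12$ to $0$.
\end{lemma}

\begin{proof}
Differentiation gives $\mathrm dA/\mathrm dh=-z^3/(6h^2)$ and $D_\ell\eta_\ell=-\xi_\ell\eta_\ell$, which yield both identities. The function $\xi_\ell$ is strictly increasing, and $A$ and $\eta_\ell$ vanish at $h=\frac14$. Integrating up to that point,
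\[\eta_\ell=\int\xi_\ell\eta_\ell\,\mathrm d\log x_\ell>\xi_\ell\int\eta_\ell\,\mathrm d\log x_\ell=\xi_\ell A.\]
Finally, $A\sim\eta_\ell$ as $h\to0$, while $A=O(z^5)$ as $z\to0$.
\end{proof}

Put $\bar n=s\eta_\ell/A$ and $\sigma^2=\bar n(\bar n/s-\xi_\ell)$. Both are of order $g$.

\begin{lemma}\label{lem:clt}
Assume \textup{(F$_\ell$)}. Then $\EE^\ell_{g,h}\,e^{t(|T|-\bar n)/\sigma}\to e^{t^2/2}$ for all real $t$. In particular, $|T|/\bar n\to1$ in every $L^p$ with $p<\infty$.
\end{lemma}

\begin{proof}
Regard $F^\ell_g$ and $A$ as functions of $x_\ell$. Then $\EE\, e^{t|T|/\sigma}=F^\ell_g(x_\ell e^{t/\sigma})/F^\ell_g(x_\ell)$, which is asymptotic to $(A(x_\ell e^{t/\sigma})/A(x_\ell))^{-s}$. Expand $\log A$ to second order using Lemma \ref{lem:param}.
\end{proof}

The total weight of triangulations with $m\ge1$ marked oriented edges is
\[M_{g,m}=\sum_{n\ge1}(6n)^{m-1}\tau_\ell(n,g)x_\ell^n.\]

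\begin{lemma}\label{lem:product}
Assume \textup{(F$_\ell$)}. Fix $q\ge2$ and $m_1,\dots,m_q\ge1$. Then
\[
\frac1{F^\ell_g}\sum\prod_{i=1}^qM_{g_i,m_i}=O(g^{1-q}),
\]
where the sum is over $g_i\ge0$ such that the numbers $\chi_i=2g_i-2+m_i$ are positive and add up to $2g-2$.
\end{lemma}

\begin{proof}
By (F$_\ell$) and Lemma \ref{lem:clt}, $M_{g_i,m_i}\le C\,\Gamma(\chi_i-\frac12)A^{-\chi_i}$. Bounded $g_i$ only affect the constant. By log-convexity, every term of
\[\sum_{a=1}^{\chi-1}\Gamma(a-\tfrac12)\Gamma(\chi-a-\tfrac12)\]
other than the first and last is $O(\Gamma(\chi-\frac52))$. So this sum is $O(\Gamma(\chi-\frac32))$. Applying this $q-1$ times bounds the sum in the lemma by $C\,\Gamma(s-q+1)A^{2-2g}$.
\end{proof}

\subsection{Type 1}

\begin{proposition}\label{prop:F1}
\textup{(F$_1$)} holds.
\end{proposition}

The proof is in Appendix \ref{app}. The next statement strengthens Theorem \ref{thm:cited}(i) by a variant of the two holes argument of \cite{BL}.

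\begin{proposition}\label{prop:L1}
\textup{(L$_1$)} holds.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:clt}, $g/|T|\to\Theta_1(h)$ in probability. So it suffices to treat $T^1_{n,g}$ with $g/n\to\Theta_1(h)$. Root it at two independent uniform edges. Along a subsequence, the pair converges locally to some $(U,U')$ with both marginals $\TT^1_h$.

Fix $t'$ with $\PP(t'\subset U')>0$, and let $t_1,t_2$ have the same perimeter and number of vertices. Balls of fixed radius around the two roots are disjoint with probability tending to one. Exchanging $t_1$ and $t_2$ at the first root therefore shows that
\[\PP(t_1\subset U,\ t'\subset U')=\PP(t_2\subset U,\ t'\subset U').\]
By Theorem \ref{thm:cited}(ii), the law of $U$ given $t'\subset U'$ is a mixture of PSHT. It is absolutely continuous with respect to the law of $\TT^1_h$, and so equals it.

Letting $t'$ run over the possible stages of a peeling exploration of $U'$, we see that $U$ and $U'$ are independent. Hence the variance of $X_b/(6n)$ tends to zero.
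\end{proof}

\section{Poisson statistics}

In this section we fix $\ell\in\{1,2\}$, assume (F$_\ell$) and (L$_\ell$), and work under $\PP_g=\PP^\ell_{g,h}$. The goal is to prove (F$_{\ell+1}$) and (L$_{\ell+1}$).

\subsection{Cutting along cycles}

A \emph{tip} is a vertex of degree $\ell$. The faces around it form an $\ell$-disc, its \emph{star}. The tip is \emph{exposed} if its star is a maximal $\ell$-disc. A \emph{tip edge} is an oriented edge starting at a tip. A \emph{pointed cycle} is an $\ell$-cycle with an orientation and a starting vertex, so each $\ell$-cycle has $2\ell$ pointed versions.

Let $\Gamma=(\gamma_1,\dots,\gamma_k)$ be vertex-disjoint pointed cycles in $T$. Cut along them, and cap each of the $2k$ boundaries with the star of a new tip. The result $T_\Gamma$ is a possibly disconnected type $\ell$ triangulation of size $|T|+k\ell$. Each $\gamma_i$ has a left tip and a right tip, with tip edges pointing to the copies of its starting vertex.

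We recover $(T,\Gamma)$ by deleting the stars and gluing. Hence, for any set $\mathcal Q$ of pairs $(T,\Gamma)$ with $T_\Gamma$ connected,
\begin{equation}\label{eq:cut}
\EE_g\#\{\Gamma:(T,\Gamma)\in\mathcal Q\}=x_\ell^{-k\ell}\,\frac{F^\ell_{g-k}}{F^\ell_g}\;\EE_{g-k}\#\{\text{$2k$-tuples of tip edges whose gluing lies in }\mathcal Q\}.
\end{equation}
This plays the role of Mirzakhani's integration formula. By (F$_\ell$),
\begin{equation}\label{eq:ratio}
F^\ell_{g-k}/F^\ell_g\sim(A/s)^{2k}=(\eta_\ell/\bar n)^{2k}.
\end{equation}

A family of tips is \emph{scattered} if the maximal $\ell$-discs containing them are at pairwise distance at least $3$, and none of these discs meets a non-contractible $\ell$-cycle. An $\ell$-cycle $\gamma$ is \emph{isolated} if it is non-separating and its two tips are scattered in $T_\gamma$.

\begin{lemma}\label{lem:top}
Let $T'$ be a type $\ell$ triangulation of positive genus. Glue $2k$ scattered tips of $T'$ in pairs, producing $T$ and $\gamma_1,\dots,\gamma_k$. Let $\cA_i\subset T$ be the possibly pinched annulus formed by the two maximal discs of the $i$th pair. Then $T$ is of type $\ell$, the $\gamma_i$ are pairwise non-homotopic, and the following hold.
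\begin{enumerate}[(i)]
\item A non-contractible $\ell$-cycle of $T$ lies in $\cA_i$ if it is homotopic to $\gamma_i$, and is disjoint from $\cA_i$ otherwise.
\item Each $\gamma_i$ is isolated, and its tips have the same maximal discs in $T_{\gamma_i}$ as in $T'$.
\item Every $\ell$-cycle homotopic to $\gamma_i$ is isolated. Exactly $2\ell$ pointed cycles in this class have an exposed left tip.
\end{enumerate}
\end{lemma}

\begin{proof}
The distance condition prevents the gluing from creating loops. The $\gamma_i$ are homologically independent, since their complement is connected. We claim that every $\ell$-cycle $\beta$ of $T$ is of one of three kinds:
\begin{enumerate}[(a)]
\item it lies in some $\cA_i$;
\item it bounds a disc in $T'$ containing no glued tip;
\item it is a non-contractible cycle of $T'$.
\end{enumerate}
Suppose first that $\beta$ is also a cycle of $T'$. If it is contractible there, its disc lies in a maximal disc, which gives (a) or (b). Otherwise we have (c).

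Suppose instead that $\beta$ changes sides at a vertex of some $\gamma_i$. The distance condition then forces $\ell=2$. It also forces one edge of $\beta$ to join the two left copies of the vertices of $\gamma_i$, and the other to join the two right copies. Each of these edges forms a $2$-cycle of $T'$ with a boundary edge of the corresponding star. This cycle is contractible because the tips are scattered, so it lies in the maximal disc of that star. This gives (a) and proves the claim.

A cycle of kind (c) avoids every $\cA_i$. It cannot bound a disc in $T$, or cobound an annulus with $\gamma_i$. Indeed, by homological independence such a region would contain no further $\gamma_j$, and so would give a disc in $T'$. This proves (i).

For (ii), apply the same classification to $T_{\gamma_i}$, which is obtained by gluing the other $k-1$ pairs. Cycles of kind (a) lie in some $\cA_j$ with $j\ne i$, and if contractible they bound a disc within it. Cycles of kind (b) bound the same disc as in $T'$. Cycles of kind (c) remain non-contractible and avoid the two discs of the $i$th pair. So these two discs remain maximal and meet no non-contractible $\ell$-cycle. They also remain at distance at least $3$.

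For (iii), let $\beta$ be homotopic to $\gamma_i$. By (i) it winds around $\cA_i$. So $T_\beta$ differs from $T_{\gamma_i}$ only in the contents of the two maximal discs. By Lemma \ref{lem:core} these discs remain maximal, and $\beta$ is isolated. Its left tip is exposed exactly when $\beta$ is the left boundary of $\cA_i$. This singles out one cycle for each orientation, with $\ell$ choices of starting vertex.
\end{proof}

\subsection{Local statistics}

\begin{lemma}\label{lem:stats}
Put $q_1=(1+8h)^{-1/2}$ and $q_2=(1+2h)^{-2}$.
\begin{enumerate}[(i)]
\item For fixed $R$ and a uniform oriented edge $e$, the largest size of a decoration meeting $B_R(T,e)$ is tight.
\item The proportion of oriented edges that are tip edges tends to $x_\ell$ in probability. The proportion that start at an exposed tip tends to $x_\ell q_\ell$.
\item For fixed $j$, the expected number of $j$-tuples of tip edges whose tips are not scattered is $o(g^j)$.
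\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the law of large numbers, the proportion of edges lying in decorations of size above $M$ converges to some $\varepsilon(M)$, which tends to $0$ as $M\to\infty$. Consider the edges $e$ whose ball of radius $2R+4$ has at most $L$ edges. Each edge of $T$ lies in $B_{R+1}(T,e)$ for at most $2L$ of them. The remaining $e$ form a small proportion when $L$ is large, by (L$_\ell$). Choose $L$ and then $M$.

(ii) Tips are interior vertices of decorations, so both proportions converge by the law of large numbers.

Tip edges in size $n+1$ are in bijection with oriented edges in size $n$. For $\ell=2$, open the edge into a digon and insert a star. For $\ell=1$, open it, insert a loop at its origin, and fill the loop with a star. Thus the expected number of tip edges is $x_\ell\,\EE(6|T|)$, and the first limit is $x_\ell$.

If $m$ is the size of the core, then by \eqref{eq:sub}
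\[|T|/m\to1+3D_\ell\log G_\ell=D_\ell\log x_{\ell+1}=\eta_\ell/\eta_{\ell+1}.\]
For $\ell=1$, the digons filled with a single star have total weight $2x_1$, so a site carries $2x_1G_1$ exposed tips on average. For $\ell=2$, a decoration is a single star with probability $x_2/G_2$, and then has two tip edges. There are $3m$ sites and $6|T|$ oriented edges. The second limit is therefore $x_1G_1\eta_2/\eta_1$ or $x_2\eta_3/(G_2\eta_2)$, which equals $x_\ell q_\ell$.

(iii) Choose $j$ independent uniform oriented edges. By (i), the maximal discs containing them have tight diameters. By (L$_\ell$), balls of any fixed radius around them are disjoint with probability tending to one. Since $\TT^\ell_h$ triangulates the plane, with probability tending to one these balls contain no non-contractible cycle. Conclude using the uniform integrability of $(|T|/g)^j$.
\end{proof}

\subsection{The factorial moments}

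\begin{proposition}\label{prop:poisson}
Under $\PP_g$, the variable $N_\ell$ converges in distribution to a Poisson variable with mean $\mu_\ell$.
\end{proposition}

\begin{proof}
First consider $k$-tuples $\Gamma$ of vertex-disjoint, non-contractible, pairwise non-homotopic pointed cycles for which $T_\Gamma$ has $q\ge2$ components. Let the $i$th component have genus $g_i$ and $m_i$ new tips. No component of the cut surface is a disc or an annulus. So the numbers $2g_i-2+m_i$ are positive, and they add up to $2g-2$. There are $O_k(1)$ ways to distribute the tips among the components. By Lemma \ref{lem:product}, the expected number of these tuples is $O(1/g)$.

Let $N^*$ count the homotopy classes of isolated cycles. The case $k=1$ of the preceding bound shows that, with probability tending to one, every non-contractible $\ell$-cycle is non-separating. By \eqref{eq:cut}, \eqref{eq:ratio} and Lemma \ref{lem:stats}(iii), the expected number of non-separating $\ell$-cycles that are not isolated tends to zero. Hence $\PP_g(N_\ell\ne N^*)\to0$.

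By Lemma \ref{lem:top}(iii), $(2\ell)^k(N^*)_k$ counts $k$-tuples of isolated pointed cycles, in distinct classes, each with an exposed left tip. These cycles are vertex-disjoint by Lemma \ref{lem:top}(i). The tuples with $T_\Gamma$ disconnected contribute $O(1/g)$, and we apply \eqref{eq:cut} to the others.

Tuples of tips that are not scattered contribute $o(1)$, by \eqref{eq:ratio} and Lemma \ref{lem:stats}(iii). By Lemma \ref{lem:top}(ii), a scattered tuple is counted exactly when its $k$ left tips are exposed. Lemmas \ref{lem:stats}(ii) and \ref{lem:clt} now give
\[
(2\ell)^k\,\EE_g(N^*)_k=x_\ell^{-k\ell}\Big(\frac{\eta_\ell}{\bar n}\Big)^{2k}(6\bar n\,x_\ell)^k(6\bar n\,x_\ell q_\ell)^k+o(1).
\]
Thus $\EE_g(N^*)_k\to\mu^k$, where
\[\mu=\frac{(6\eta_\ell)^2\,x_\ell^{2-\ell}\,q_\ell}{2\ell}.\]
This equals $z^2/(2h)$ for $\ell=1$ and $z^2/(4h^2)$ for $\ell=2$, so $\mu=\mu_\ell$.
\end{proof}

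\subsection{From type $\ell$ to type $\ell+1$}

\begin{proposition}\label{prop:induct}
\textup{(F$_{\ell+1}$)} and \textup{(L$_{\ell+1}$)} hold.
\end{proposition}

\begin{proof}
The first statement follows from \eqref{eq:step} and Proposition \ref{prop:poisson}.

For the second, call an edge \emph{bare} if it is a core edge with the trivial decoration. Suppose that every decoration meeting $B_{R+1}(T,e)$ has size at most $M$. Then we can decide whether $e$ is bare, and find its ball of radius $R$ in the core, by collapsing only the $\ell$-discs with at most $M$ interior vertices. This depends only on a ball of $T$ whose radius is bounded in terms of $R$ and $M$.

By Lemma \ref{lem:stats}(i), the supposition fails with probability tending to zero as $M\to\infty$, uniformly for large $g$. The same bound passes to $\TT^\ell_h$. So its decorations are finite, and its core is a triangulation of the plane. Let $U$ be the core of $\TT^\ell_h$ conditioned on the root being bare. By (L$_\ell$), the empirical law of core balls around bare edges converges in probability to the law of the ball in $U$.

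Given the core, its edges are bare independently with probability $1/G_\ell$. So the same convergence holds for the empirical law over all core edges. It also survives conditioning on $\{N_\ell=0\}$, whose probability tends to $e^{-\mu_\ell}>0$. This gives (L$_{\ell+1}$) with limit $U$.

For $\ell=2$, we have $U=\TT^3_h$ by definition. For $\ell=1$, sample a rooted type 2 triangulation of genus $g$ with probability proportional to $x_2^{|T|}$. By Lemma \ref{lem:clt}, it also converges locally to $U$. Gluing two loopless pieces along a simple cycle creates no loop, so $\PP(t\subset T)=C_{g,p}\,x_2^v$ for some constants $C_{g,p}$. This form passes to the limit, and Theorem \ref{thm:cited}(iii) gives $U=\TT^2_h$.
\end{proof}

Together with Propositions \ref{prop:F1} and \ref{prop:L1}, this proves (F$_\ell$) and (L$_\ell$) for $\ell=1,2,3$.

\section{Triangulations of a fixed size}

It remains to condition on the size. We use the decorations to smooth its distribution.

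\begin{lemma}\label{lem:llt}
Let $\ell\in\{1,2,3\}$, and let $n=\bar n+O(1)$ be an integer. The following hold under $\PP^\ell_{g,h}$.
\begin{enumerate}[(i)]
\item $\PP(|T|=n)\sim1/(\sqrt{2\pi}\,\sigma)$.
\item Let $\mathcal E$ be an event depending only on the core. If $\PP(\mathcal E)\to c(h)$ locally uniformly, with $c$ continuous, then $\PP(\mathcal E\mid |T|=n)\to c(h)$.
\item $\EE\big(X_b/(6n)\bigm| |T|=n\big)\to\PP(B_R(\TT^\ell_h)=b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be $1$, $\mathbf 1_{\mathcal E}$ or $X_b/(6\bar n)$, and let $c=\lim\EE X$. Put $p(j)=\EE(X\mathbf 1_{|T|=j})$.

We first claim that $\sum_jp(j)\,\delta_{(j-\bar n)/\sigma}$ converges weakly to $c$ times the standard Gaussian law. For $X=1$ this is Lemma \ref{lem:clt}. In the third case it follows because $X\to c$ in $L^1$. In the second case, let $x_\ell(h')=x_\ell(h)e^{t/\sigma}$. Then
\[\EE\big(\mathbf 1_{\mathcal E}\,e^{t(|T|-\bar n)/\sigma}\big)=\PP^\ell_{g,h'}(\mathcal E)\;\EE\, e^{t(|T|-\bar n)/\sigma}\to c\,e^{t^2/2},\]
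which proves the claim.

Next we show that $|p(j+1)-p(j)|\le C/g$ for all $j$. Let $S_m$ be the total size of $m$ independent decorations. The size of one decoration takes the values $0$ and $1$ with probabilities bounded below. Fourier inversion therefore gives
\[
|\PP(S_m=j+1)-\PP(S_m=j)|\le\frac1{2\pi}\int_{-\pi}^{\pi}|t|\,e^{-c'mt^2}\,\mathrm dt\le\frac Cm .
\]
So it suffices to express $p$ as a mixture, of total mass $\EE X=O(1)$, of translates of the laws of $S_m$ with $m\ge g$.

In the first two cases we condition on the core. In the third, write $X_b$ as a sum over oriented edges $e$. For each term, condition on the core and on the decorations that contain an edge of $B_R(T,e)$. There are boundedly many of these. Changing any other decoration alters neither the ball nor this set of sites. So the other decorations, of which there are at least $g$, are still independent with their original law. This proves the bound.

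Since $\sigma^2\asymp g$, for any fixed $\varepsilon>0$ we obtain
\[\sigma\,p(n)=\frac1{2\varepsilon}\sum_{|j-\bar n|\le\varepsilon\sigma}p(j)+O(\varepsilon)+o(1).\]
Letting $g\to\infty$ and then $\varepsilon\to0$ gives $\sigma p(n)\to c/\sqrt{2\pi}$. All three statements follow.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:local}, \ref{thm:count} and \ref{thm:poisson}]
Choose $h$ with $\Theta_\ell(h)=s/(2n)$, so that $\bar n=n$. By Lemma \ref{lem:param}, $h\to\Theta_\ell^{-1}(\theta)$. Theorem \ref{thm:local} is then Lemma \ref{lem:llt}(iii). Theorem \ref{thm:poisson} follows from Proposition \ref{prop:poisson} and Lemma \ref{lem:llt}(ii). Finally,
\begin{equation}\label{eq:final}
\tau_\ell(n,g)=6n\,x_\ell^{-n}F^\ell_g(h)\,\PP^\ell_{g,h}(|T|=n).
\end{equation}
Inserting (F$_\ell$) and Lemma \ref{lem:llt}(i) gives Theorem \ref{thm:count}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:sys} and \ref{cor:ratio}]
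For a type 1 triangulation, $\mathrm{sys}\ge2$ means $N_1=0$. The condition $\mathrm{sys}\ge3$ means that, in addition, the core has $N_2=0$. By Proposition \ref{prop:poisson}, these events have limiting Boltzmann probabilities $e^{-\Lambda_2}$ and $e^{-\Lambda_3}$. Now apply Lemma \ref{lem:llt}(ii).

For the ratios, use \eqref{eq:final} at $(n,g)$, $(n-1,g)$ and $(n,g-1)$ with the same $h$. Then apply Lemma \ref{lem:llt}(i) and \eqref{eq:ratio}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:F1}}\label{app}

Write $x=x_1$, $D=D_1$, $\eta=\eta_1$ and $x_c=1/(12\sqrt3)$. The Goulden--Jackson recurrence \cite{GJ} for $\tau=\tau_1$, with $\tau(0,0)=1$, is
\begin{align*}
(n+1)\tau(n,g)={}&4n(3n-2)(3n-4)\tau(n-2,g-1)+4(3n-1)\tau(n-1,g)\\
&+4\sum_{i+j=n-2}\ \sum_{g_1+g_2=g}(3i+2)(3j+2)\tau(i,g_1)\tau(j,g_2)+2\cdot\mathbf 1_{n=g=1}.
\end{align*}
Put $Q_g=\sum_n\tau(n,g)x^n$, $R_g=(3D+2)Q_g$ and $K=1-12x-24x^2R_0$. For $g\ge1$ the recurrence becomes
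\begin{equation}\label{eq:ode}
KR_g+Q_g=36x^2(D+2)(D+\tfrac43)R_{g-1}+12x^2\sum_{i=1}^{g-1}R_iR_{g-i}+6x\,\mathbf 1_{g=1}.
\end{equation}
Let $r=(1+8h)^{-1/2}$, so that $x=r(1-r^2)/8$. Substitution in the equations of genus $0$ and $1$ verifies
\[
Q_0=\frac{3r-1}{r^2(1+r)},\qquad R_0=\frac4{r^2(1+r)},\qquad K=\frac{3r^2-1}2=z^2r^2,\qquad Q_1=\frac x{rK^2}.
\]
In particular $\eta=\sqrt K/(6x)$.

The series $1-K$ has non-negative coefficients and equals $1$ at $x_c$. Hence $\Re K>0$ for $|x|\le x_c$, $x\ne x_c$. Since $\mathrm dx/\mathrm dr=-K/4$, the function $r$ is holomorphic at all these points. Equation \eqref{eq:ode} is linear of first order in $Q_g$, so by induction each $Q_g$ is holomorphic for $|x|<x_c$.

\paragraph{Step 1: the variable $A$.}
Put $y=1/(6x)$, so that $\mathrm dA/\mathrm dy=\sqrt K$. This has positive real part, so $A$ is injective on the half-plane $\Re y\ge y_c=1/(6x_c)$.

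The function $K$ is real only for real $x$, and $K=1-2/y+O(y^{-2})$. So $\Im K$ has the sign of $\Im y$, and $\Re A(y_c+it)$ decreases strictly from $0$ as $|t|$ grows. Since $A\sim y$ at infinity, the image of the open half-plane contains $\{\Re A\ge0\}\setminus\{0\}$.

We may therefore use $A$ as a coordinate on $\{\Re A>0\}$. Put $\partial=-\mathrm d/\mathrm dA$, so that $D=\eta\,\partial$. At infinity $x\sim1/(6A)$. Near $A=0$, both $r$ and $K$ are convergent series in $A^{2/5}$, and $|K|\asymp|A|^{2/5}$.

For $a>0$, let $\cS_a$ consist of the holomorphic functions on $\{\Re A>0\}$ with $\partial^kf=O(|A|^{-a-k})$ for all $k\ge0$. For $a\ge\frac12$, let
\[\cP_a=\cS_a\cap(\mathbb CA^{-a}+\cS_{a-2/5}).\]
For both families, indices add under multiplication and increase by one under $\partial$. Set $\phi=K^{-3/4}r^{-1/2}$. The expansions at $0$ and at infinity show that
\[\frac1\eta,\ \frac1{K\eta},\ \frac{\partial\eta}\eta,\ \frac{\partial\phi}\phi\in\cP_1,\qquad\frac\phi\eta\in\cP_{1/2}.\]

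\paragraph{Step 2: a normal form.}
Write $Q_g=\phi W_g$, so that $W_1=\phi/(6\eta)$. Define
\[e=\frac{\partial\phi}\phi+\frac2{3\eta},\qquad p=e+\frac1{3K\eta}.\]
Then $R_g=3\eta\phi(\partial+e)W_g$. Divide \eqref{eq:ode} by $3K\eta\phi$. The left side becomes $(\partial+p)W_g$.

The operator acting on $W_{g-1}$ becomes a product of three factors $\partial+f$ with $f\in\cP_1$. Its $\partial^2$ coefficient is $3\partial\phi/\phi+3\partial\eta/\eta+4/\eta$. This equals $p$, because $D\log r=(K-1)/(3K)$. So for $g\ge2$, the difference $E_g=W_g-\partial^2W_{g-1}$ satisfies
\begin{equation}\label{eq:normal}
(\partial+p)E_g=Y_g:=b_1\partial W_{g-1}+b_0W_{g-1}+\frac\phi\eta\sum_{i=1}^{g-1}(\partial+e)W_i\cdot(\partial+e)W_{g-i},
\end{equation}
where $b_1\in\cP_2$ and $b_0\in\cP_3$ do not depend on $g$.

We have $p=\partial I/I$ for $I=x\phi/r$. The modulus of $I$ is comparable to $|A|^{-3/10}$ for $|A|\le1$, and to $|A|^{-1}$ for $|A|\ge1$. If $Y\in\cS_{a+1}$, the only solution of $(\partial+p)E=Y$ that is bounded at $+\infty$ is
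\[E(A)=I(A)^{-1}\int_0^\infty(IY)(A+t)\,\mathrm dt.\]
Since $|I(A+t)|\le C|I(A)|$, this is $O(|A|^{-a})$. The equation then gives $E\in\cS_a$.

Also $p-\frac3{10A}\in\cS_{3/5}$. So if $Y\in\cP_{a+1}$, subtracting a multiple of $A^{-a}$ shows that $E\in\cP_a$. By induction,
\[W_g\in\cP_{\alpha_g},\qquad\alpha_g=2g-\tfrac32.\]
Let $\gamma_gA^{-\alpha_g}$ be the leading term of $W_g$ at $A=0$.

\paragraph{Step 3: uniform bounds.}
Every $f\in\cS_a$ can be written as $f(A)=\int_0^\infty e^{-uA}\hat f(u)\,\mathrm du$, with
\[\|f\|_a:=\sup_{u>0}u^{1-a}|\hat f(u)|<\infty.\]
For $a>1$, use the inversion integral on the line $\Re A=1/u$. For $a\le1$, apply this to $\partial f$. Under this transform, $\partial$ becomes multiplication by $u$ and products become convolutions. Hence
\[
\|\partial f\|_{a+1}=\|f\|_a,\qquad\|f_1f_2\|_{a_1+a_2}\le\frac{\Gamma(a_1)\Gamma(a_2)}{\Gamma(a_1+a_2)}\|f_1\|_{a_1}\|f_2\|_{a_2}.
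\]

Put $\omega_g=\|W_g\|_{\alpha_g}$. By \eqref{eq:normal},
\[\|E_g\|_{\alpha_g}\le\|Y_g\|_{\alpha_g+1}+\|p\|_1\|E_g\|_{\alpha_g}/\alpha_g,\]
and the last term can be absorbed for large $g$. The linear terms of $Y_g$ have norm $O(g^{-2}\omega_{g-1})$. The $i$th quadratic term has norm at most
\[C\,\frac{\Gamma(2i-\frac12)\Gamma(2g-2i-\frac12)}{\Gamma(2g-\frac12)}\,\omega_i\omega_{g-i}\le C'\binom{2g}{2i}^{-1}\omega_i\omega_{g-i}.\]
After enlarging $C$, we obtain for all $g\ge2$
\begin{equation}\label{eq:omega}
\omega_g-\omega_{g-1}\le\|E_g\|_{\alpha_g}\le C\sum_{1\le i\le g/2}\binom{2g}{2i}^{-1}\omega_i\,\omega_{g-i}.
\end{equation}

We claim that $\omega_g$ is bounded. Let $m_g=\max(1,\omega_1,\dots,\omega_g)$. Comparison with the Catalan recurrence shows that $\rho=\limsup m_g^{1/g}$ is finite. Fix $\delta>0$ with $(\rho+1)\delta^2\le\frac12$, and use $\binom{2g}{2i}\ge(g/i)^{2i}$. The terms of \eqref{eq:omega} with $i\le\delta g$ sum to $O(g^{-2})m_{g-1}$. For the others, the binomial coefficient is at least $4^{\delta g}$. So for every $\varepsilon>0$,
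\[m_g\le(1+Cg^{-2})\,m_{g-1}+C_\varepsilon\, g\,4^{-\delta g}(\rho+\varepsilon)^g.\]
This gives $\rho\le\max(1,4^{-\delta}\rho)$, so $\rho=1$. The last term is then summable for small $\varepsilon$, which proves the claim.

Now \eqref{eq:omega} gives $\|E_g\|_{\alpha_g}=O(g^{-2})$. The bounded functions $w_g(u)=u^{1-\alpha_g}\hat W_g(u)$ satisfy $w_g-w_{g-1}=u^{1-\alpha_g}\hat E_g$, so they converge uniformly on $(0,\infty)$. Since $W_g\in\cP_{\alpha_g}$, we have $w_g(u)\to\gamma_g/\Gamma(\alpha_g)$ as $u\to\infty$.

It follows that $S=\lim_g\gamma_g/\Gamma(\alpha_g)$ exists, and that $w_g(u)\to S$ as $g,u\to\infty$ jointly. Therefore, locally uniformly for real $A>0$,
\begin{equation}\label{eq:W}
W_g(A)=\int_0^\infty e^{-uA}u^{\alpha_g-1}w_g(u)\,\mathrm du=(S+o(1))\,\Gamma(\alpha_g)A^{-\alpha_g}.
\end{equation}

\paragraph{Step 4: the constant.}
Put $\epsilon=1-x/x_c$, $k=\sqrt{2/3}$ and $a_*=8\sqrt3/5$. As $\epsilon\downarrow0$,
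\[K\sim k\epsilon^{1/2},\qquad A\sim a_*k^{1/2}\epsilon^{5/4},\qquad3\eta\phi\sim6\cdot3^{3/4}k^{-1/4}\epsilon^{-1/8}.\]
Thus $R_g\sim-18k^{1-g}u_g\,\epsilon^{(1-5g)/2}$, where $u_g$ is determined by
\[(\alpha_g+\tfrac3{10})\gamma_g=-3^{1/4}k\,a_*^{2g-1/2}u_g.\]
The formula for $Q_1$ and the leading terms of \eqref{eq:ode} give
\[u_1=-\frac1{48},\qquad u_g=\frac{25(g-1)^2-1}{48}\,u_{g-1}-\frac12\sum_{i=1}^{g-1}u_iu_{g-i}.\]
This is the recurrence for the formal solution of Painlev\'e I. It is known \cite{Ka,GIKM} that
\[u_g\sim-\frac{3^{1/4}}{2\pi^{3/2}}\,\Gamma(2g-\tfrac12)\,a_*^{1/2-2g}.\]
Hence $S=1/\sqrt{2\pi^3}$.

Finally, apply the proof of Lemma \ref{lem:clt} to \eqref{eq:W}. It shows that $n/\bar n\to1$ in probability under the weights $\tau(n,g)x^n$. Since $n\ge2g-1$, bounded convergence gives $F^1_g\sim Q_g/(6\bar n)$. As $\alpha_g=s+1$ and $\phi/(6\eta)=hz^{-5/2}$, this is (F$_1$).\qed

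\end{document}
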